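\documentclass[11pt,twoside,reqno]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\sj}{\mathsf j}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

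\title[Floquet stability of non-rigid Euler flows]
{Floquet stability of non-rigid stationary Euler flows in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth stationary solutions of the three-dimensional incompressible Euler equations that are not rigid motions and whose linearized evolution is bounded in the energy norm for all time. Such a flow exists in every domain that has an $m$-fold rotational symmetry, $m\ge5$, and is close enough to a given bounded axisymmetric domain. It need not have any continuous symmetry. All particles have a common period, so the linearized equation is a periodic Hamiltonian system with bounded coefficients, and the symmetry places it in the central zone of Floquet stability. Higher Sobolev norms grow at most polynomially, and small nonlinear perturbations remain small for algebraically long times. For $m=3,4$ the same construction yields exponentially unstable flows.
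\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\Omega\subset\R^3$ be a bounded smooth domain with outer normal $\bn$. The velocity of an ideal fluid filling $\Omega$ solves
\begin{equation}\label{eq:euler}
\partial_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \Div u=0,\qquad u\cdot\bn|_{\partial\Omega}=0.
\end{equation}
Let $H$ be the $L^2$ closure of the smooth divergence-free fields tangent to the boundary, complexified when convenient, and let $H^k_\sigma=H\cap H^k$. For a smooth steady solution $U$, the linearized equation
\begin{equation}\label{eq:lin}
\partial_tv+(U\cdot\nabla)v+DU\,v+\nabla q=0,\qquad v(t)\in H,
\end{equation}
generates a group $G(t)$ on $H$. We call $U$ \emph{linearly stable} if
\begin{equation}\label{eq:stable}
\sup_{t\ge0}\|G(t)\|_{H\to H}<\infty.
\end{equation}
A rigid rotation of an axisymmetric domain has this property, because $G(t)$ is then an isometry. We show that rigid motions are not the only examples.

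\subsection{The stability problem in three dimensions}

In the plane, Arnold's variational criterion provides many stable flows \cite{AK}. In three dimensions the quadratic form behind that criterion is indefinite \cite{Ro,SV}, and instabilities are abundant. A hyperbolic stagnation point, or any positive Lyapunov exponent of the particle flow, causes exponential growth \cite{FV91,FV92,LH}. So does an elliptical eddy \cite{Ba,Pi}. Parallel shear flows may avoid exponential growth, but they grow algebraically \cite{EP}.

These results have led to the expectation that steady three-dimensional flows are unstable as a rule; see \cite{EG,FS,FY}. Certain symmetric flows, such as the vortex columns treated by Gallay and Smets \cite{GS}, have no exponential growth. To our knowledge, however, only rigid motions were known to satisfy \eqref{eq:stable}. This leaves two questions. Is any other steady flow linearly stable? Can such a flow be genuinely three-dimensional, in the sense that it commutes with no nonzero Killing field? We answer both affirmatively.

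\subsection{Twist and Floquet multipliers}

On a family of invariant tori with action--angle variables $(\theta,I)$, particles move according to $\dot\theta=\varpi(I)$. A covector $(k,\ell)$ is carried to $(k,\ell-t\,k\cdot\varpi'(I))$, and $k\cdot\varpi'$ is called the twist.

Dai \cite{Dai} observed that the cutoff in Gavrilov's compactly supported flow \cite{Ga} forces a critical torus, where the twist of the axisymmetric modes vanishes. On that torus the covector is periodic. The short-wave amplitude then obeys a periodic trace-free $2\times2$ system, and its growth is decided by Floquet multipliers. Dai computed these by perturbing a limit with identity monodromy. The averaged first correction has negative determinant, which gives exponential instability. This reduction to Floquet theory at zero twist is our starting point.

\subsection{Main results}

Let $Jx=e_3\times x$, let $R_t=e^{tJ}$, and let $K(x)=Jx$ be the rigid rotation. Fix a bounded connected axisymmetric domain $\Omega_0=\{h_0<0\}$. Here $h_0$ is smooth, axisymmetric, equal to a positive constant outside a compact set, and $\nabla h_0\ne0$ on $\{h_0=0\}$. Balls, spherical shells and solid tori are all allowed. For an integer $m\ge3$ we write $\tau=2\pi/m$. The particle flow of $U$ is denoted by $X_t$.

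\begin{theorem}\label{thm:main}
Let $m\ge5$. There is $\delta>0$ with the following property. Suppose that $h\in C^\infty(\R^3)$ satisfies
\begin{equation}\label{eq:h}
h\circ R_\tau=h,\qquad \|h-h_0\|_{C^8(\R^3)}<\delta.
\end{equation}
Then $\Omega=\{h<0\}$ carries a steady solution $U\in C^\infty(\overline\Omega)$ of \eqref{eq:euler} such that $X_\tau=R_\tau$ and
\begin{equation}\label{eq:main}
\sup_{t\in\R}\|G(t)\|_{H\to H}<\infty.
\end{equation}
For every integer $k\ge1$ there are $C_k$ and $N_k$ such that
\begin{equation}\label{eq:main-Hk}
\|G(t)\|_{H^k_\sigma\to H^k_\sigma}\le C_k(1+|t|)^{N_k},\qquad t\in\R.
\end{equation}
\end{theorem}

No symmetry is imposed on the perturbations. A nonzero Killing field tangent to the boundary of a bounded domain is a rotation about a symmetry axis of that domain. Hence $U$ is not a rigid motion unless $\Omega$ is axisymmetric.

\begin{corollary}\label{cor:nonlinear}
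Let $U$ be as in Theorem~\ref{thm:main}, and let $s\ge3$ be an integer. There are $a,d_0,C>0$ such that, if $u_0\in H^s_\sigma$ and $\|u_0-U\|_{H^s}\le d\le d_0$, then the $H^s$ solution of \eqref{eq:euler} with datum $u_0$ exists on $[0,d^{-a}]$ and satisfies there
\[
\|u(t)-U\|_{H^s}\le d^{1/2},\qquad \|u(t)-U\|_{L^2}\le C\|u_0-U\|_{L^2}.
\]
\end{corollary}

The construction of $U$ works for every $m\ge3$. With $z=x_1+ix_2$, consider the perturbed balls
\begin{equation}\label{eq:family}
\Omega_{m,\eps}=\bigl\{|x|<3/2:\ |x|^2<1+\eps\,x_3\re z^m\bigr\},
\end{equation}
and let $U_{m,\eps}$ be the flow that Proposition~\ref{prop:construction} provides in $\Omega_{m,\eps}$.

\begin{theorem}\label{thm:threshold}
Fix $m\ge3$. For all sufficiently small $\eps\ne0$, the flow $U_{m,\eps}$ commutes with no nonzero Killing field of $\R^3$. It is linearly stable if $m\ge5$. If $m=3$ or $m=4$, then
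\[
\liminf_{t\to\infty}\frac1t\log\|G(t)\|_{\rm ess}>0.
\]
\end{theorem}

Here $\|\cdot\|_{\rm ess}$ is the distance to the compact operators on $H$. We do not claim nonlinear stability for all time, nor uniform bounds in $H^k$ for $k\ge1$. In particular, our results do not contradict the instability in vorticity norms emphasized by Yudovich \cite{Yu}.

\subsection{Motivation of the main results}

Every steady flow satisfies $\|G(t)\|^2\ge\|DX_t\|_{L^\infty}$; see Corollary~\ref{cor:twist}. A linearly stable flow therefore has no twist anywhere. In the language of \cite{Dai}, every torus must be critical for every mode. We achieve this by making the flow isochronous, so that all particles have a common period.

The Floquet reduction then applies to the whole linearized equation, and not only to one ray. In the frame of the particles, the equation is a periodic Hamiltonian system on $H$. Its coefficients are bounded operators, its Hamiltonian is positive, and its frequencies are essentially bounded by the vorticity, which is close to $2$. Without further structure the period is $2\pi$ and parametric resonance occurs. The identity $X_\tau=R_\tau$ shortens the period of the coefficients to $2\pi/m$. The first resonance then lies at the frequency $m/2$, which is out of reach precisely when $m\ge5$.

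The construction is governed by a similar count. We solve the Lagrangian equations with a periodicity condition in a rotating frame. The linearized problem is invertible because the Coriolis frequencies lie in $[-2,2]$, while the nonzero time frequencies are multiples of $m\ge3$. Local uniqueness then forces the solution to be steady.

\subsection{Relation to prior work}

The value $m=4$ is known as a threshold in the physics literature. Le Diz\`es and Eloy \cite{LE,EL} studied a vortex in a weak $m$-polar strain and found first-order resonances only for $m\le4$. The computation in Section~\ref{sec:growth} is an instance of their multipolar instability, organized as in \cite{Dai}. The absence of such resonances does not imply stability, since it controls neither the twist nor the higher-order terms nor the discrete spectrum. Craik \cite{Cr} found that elliptical flows in a rotating frame can be free of short-wave instability; those flows are not steady in an inertial frame.

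Non-axisymmetric equilibria with closed field lines go back to Lortz \cite{Lo}. Planar isochronous flows are discussed by Drivas and Elgindi \cite{DE}, and deformations of steady flows with controlled streamlines are constructed in \cite{CDG}. Our construction uses the absence of derivative loss in Lagrangian variables \cite{EM}, in the form given by Weber's formula \cite{Co}. Equation \eqref{eq:comoving} below is the Jacobi equation in the form used by Ebin, Misio\l ek and Preston \cite{EMP}. Lemma~\ref{lem:krein} is a version of the Lyapunov--Krein criterion for the central stability zone; see \cite{DK}. We prove it because our skew-adjoint operator need not be invertible. The contribution of this paper is the construction of steady Euler flows to which that criterion applies, and the resulting stability theorems.

Section~\ref{sec:construction} constructs the equilibria. Section~\ref{sec:frame} writes the linearized equation and its short-wave limit in the frame of the particles. Section~\ref{sec:growth} treats the family \eqref{eq:family}. Section~\ref{sec:stability} proves the stability estimates and the main results. Appendix~\ref{app} shows that the equilibria are smooth.

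\section{Isochronous equilibria with discrete symmetry}\label{sec:construction}

Let $\PP$ be the orthogonal projection of $L^2(\Omega_0)$ onto $H$; its kernel consists of the gradients. We use the standard estimate
\begin{equation}\label{eq:divcurl}
\|\PP f\|_{H^k}\le C_k\bigl(\|\curl f\|_{H^{k-1}}+\|f\|_{L^2}\bigr),\qquad k\ge1,
\end{equation}
valid whenever the right side is finite; see \cite[Appendix~I]{Te}. We write $\langle f\rangle$ for the average over $\Omega_0$, and $H^k_*$ for the functions in $H^k$ with zero average.

\subsection{A family of div--curl systems}

\begin{lemma}\label{lem:elliptic}
Let $B$ be a constant Hermitian $3\times3$ matrix with $\frac13\le B\le\frac53$, and let $k\ge1$. The map
\[
\phi\longmapsto\bigl(\PP(B\phi),\ \Div\phi-\langle\Div\phi\rangle,\ \phi\cdot\bn|_{\partial\Omega_0}\bigr)
\]
is an isomorphism from $H^k(\Omega_0;\mathbb C^3)$ onto $H^k_\sigma\times H^{k-1}_*\times H^{k-1/2}(\partial\Omega_0)$. Its inverse is bounded uniformly in $B$.
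\end{lemma}

\begin{proof}
The image of $\phi$ is $(f,f_1,f_2)$ if and only if $\phi=B^{-1}(f+\nabla q)$, where
\[
\Div\bigl(B^{-1}(f+\nabla q)\bigr)=f_1+\frac1{|\Omega_0|}\int_{\partial\Omega_0}f_2,\qquad
\bn\cdot B^{-1}(f+\nabla q)\big|_{\partial\Omega_0}=f_2.
\]
This is a coercive Neumann problem whose compatibility condition holds. The Lax--Milgram lemma gives a solution, unique up to a constant, and elliptic regularity gives $q\in H^{k+1}$. The constants depend on $B$ only through its upper and lower bounds.
\end{proof}

The lemma applies to
\begin{equation}\label{eq:Bl}
B_0=\Id,\qquad B_\ell=\Id+\frac{2J}{i\ell}\quad(\ell\in m\mathbb Z\setminus\{0\}),
\end{equation}
since $B_\ell$ is Hermitian with eigenvalues $1$ and $1\pm2/\ell$, and $|\ell|\ge3$.

\subsection{The periodic Lagrangian problem}

Put $\T_\tau=\R/\tau\mathbb Z$ and
\[
\cX=H^1\bigl(\T_\tau;H^4(\Omega_0;\R^3)\bigr),
\]
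with a rotation-invariant Sobolev norm. We write $\bar f$ for the time average of $f$, and $f^\sharp=f-\bar f$. We look for particle paths of the form $R_tY(t,x)$, where $Y=x+\zeta$ and $\zeta\in\cX$. For $R_\tau$-invariant $h$ with $h-h_0\in C^8_b(\R^3)$, define
\begin{equation}\label{eq:F}
\mathcal F(\zeta,h)=\Bigl(\PP\bigl[DY^\tp(\dot Y+JY)\bigr]^\sharp+\PP\bar\zeta,\ \ \det DY-\langle\det DY\rangle,\ \ h(R_tY)\big|_{\partial\Omega_0}\Bigr).
\end{equation}
The term $\PP\bar\zeta$ fixes the freedom of relabeling the particles. The last entry is $\tau$-periodic because $h\circ R_\tau=h$.

\begin{proposition}\label{prop:construction}
Let $m\ge3$. There is $\delta>0$ such that, for $h$ satisfying \eqref{eq:h}, the equation $\mathcal F(\zeta,h)=0$ has a unique small solution $\zeta\in\cX$. It is a $C^1$ function of $h$ and vanishes at $h=h_0$. If $h$ is smooth, then $\Phi=Y(0,\cdot)$ is a smooth diffeomorphism from $\overline\Omega_0$ onto $\overline\Omega$, with constant Jacobian, and
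\begin{equation}\label{eq:invariance}
R_tY(t,x)=\Phi(R_tx).
\end{equation}
The field $U=(D\Phi\,K)\circ\Phi^{-1}$ is a steady solution of \eqref{eq:euler}, with $X_t=\Phi\circ R_t\circ\Phi^{-1}$ and $X_\tau=R_\tau$.
\end{proposition}

\begin{proof}
\emph{Step 1: solvability.} We regard $\mathcal F$ as a map into
\[
L^2(\T_\tau;H^4_\sigma)\times H^1(\T_\tau;H^3_*)\times H^1\bigl(\T_\tau;H^{7/2}(\partial\Omega_0)\bigr).
\]
The identity
\begin{equation}\label{eq:weber}
\curl(DY^\tp V)=\sum_{i=1}^3\nabla V^i\times\nabla Y^i
\end{equation}
and \eqref{eq:divcurl} give $\|\PP(DY^\tp V)\|_{H^4}\le C\|Y\|_{H^4}\|V\|_{H^4}$. Hence the first entry of $\mathcal F$ is a bounded polynomial map. So is the second, since $H^1(\T_\tau;H^3)$ is an algebra. The third is $C^1$ in $(\zeta,h)$ by the usual composition estimates. Also $\mathcal F(0,h_0)=0$.

Since $D\zeta^\tp Jx=\nabla(\zeta\cdot Jx)+J\zeta$, the derivative in $\zeta$ at $(0,h_0)$ is
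\begin{equation}\label{eq:DF}
\zeta\longmapsto\Bigl(\PP(\dot\zeta+2J\zeta)^\sharp+\PP\bar\zeta,\ \ \Div\zeta-\langle\Div\zeta\rangle,\ \ \nabla h_0\cdot\zeta\big|_{\partial\Omega_0}\Bigr).
\end{equation}
Expand $\zeta=\sum_{\ell\in m\mathbb Z}\zeta_\ell e^{i\ell t}$. The Fourier coefficients of the first entry are $i\ell\,\PP(B_\ell\zeta_\ell)$ for $\ell\ne0$ and $\PP\zeta_0$ for $\ell=0$. By Lemma~\ref{lem:elliptic} and Plancherel's theorem, \eqref{eq:DF} is an isomorphism. The implicit function theorem gives a solution, unique in a small ball of $\cX$ centered at the origin.

\emph{Step 2: symmetry.} For $s\in\R$, the transformation
\[
\zeta(t,x)\longmapsto R_{-s}\zeta(t-s,R_sx)
\]
is an isometry of $\cX$. It replaces $R_tY(t,x)$ by $R_{t-s}Y(t-s,R_sx)$. Since $\Omega_0$ is axisymmetric, it commutes with $\PP$ and with both averages, and so it preserves the equation $\mathcal F(\cdot,h)=0$. By uniqueness it fixes $\zeta$. Taking $s=t$ gives \eqref{eq:invariance}. Periodicity of $Y$ then gives $\Phi\circ R_\tau=R_\tau\circ\Phi$. The second entry of \eqref{eq:F} shows that $\det D\Phi$ is constant. Smoothness of $\Phi$ is proved in Appendix~\ref{app}.

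\emph{Step 3: the steady flow.} For small $\delta$, the map $\Phi$ is $C^1$-close to the inclusion and is therefore an embedding. The surface $\partial\Omega=\{h=0\}$ is a normal graph over $\partial\Omega_0$. The set $\Phi(\partial\Omega_0)$ is open and closed in it and meets each of its components. Thus $\Phi(\partial\Omega_0)=\partial\Omega$ and $\Phi(\Omega_0)=\Omega$.

The flow of $U$ is $\Phi\circ R_t\circ\Phi^{-1}$. It preserves volume and $\Omega$, and it equals $R_\tau$ at time $\tau$. Let $\Xi_t=\Phi\circ R_t=R_tY$. Then $D\Xi^\tp\dot\Xi=DY^\tp(\dot Y+JY)$. The two terms in the first entry of \eqref{eq:F} vanish separately, so $\PP(D\Xi^\tp\dot\Xi)$ is independent of $t$. Consequently
\[
D\Xi^\tp\ddot\Xi=\partial_t(D\Xi^\tp\dot\Xi)-\tfrac12\nabla|\dot\Xi|^2
\]
is a gradient. As $\ddot\Xi=((U\cdot\nabla)U)\circ\Xi$, the field $(U\cdot\nabla)U$ is a gradient on $\Omega$.
\end{proof}

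\section{The linearized operator in the frame of the particles}\label{sec:frame}

In this section $U$ is any smooth steady solution in $\Omega$, with vorticity $\omega$. Let $\Phi:\overline\Omega_0\to\overline\Omega$ be any smooth diffeomorphism with constant Jacobian $c>0$. The reference domain need not be axisymmetric here, and the choice $\Omega_0=\Omega$, $\Phi=\mathrm{id}$ is allowed. Set
\[
\Xi_t=X_t\circ\Phi,\qquad F_t=D\Xi_t,\qquad g_t=F_t^\tp F_t,\qquad
b=\curl(F_t^\tp\dot\Xi_t)=c\,F_t^{-1}(\omega\circ\Xi_t).
\]
By Cauchy's vorticity formula, $b$ is independent of $t$. For the flows of Proposition~\ref{prop:construction},
\begin{equation}\label{eq:gb}
g_t=DY^\tp DY,\qquad b=\curl\bigl[DY^\tp(\dot Y+JY)\bigr].
\end{equation}

\subsection{The Hamiltonian form}

Define bounded operators on $H$, over $\Omega_0$, by
\[
\cG(t)w=\PP(g_tw),\qquad \cJ w=-\PP(b\times w).
\]
The operator $\cG(t)$ is self-adjoint and lies between the extreme eigenvalues of $g_t$ over $\overline\Omega_0$. The operator $\cJ$ is skew-adjoint, with $\|\cJ\|\le\|b\|_{L^\infty}$.

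\begin{lemma}\label{lem:frame}
A field $v$ solves \eqref{eq:lin} if and only if $w=F_t^{-1}(v\circ\Xi_t)$ takes values in $H$ and solves
\begin{equation}\label{eq:comoving}
\partial_t(g_tw)+b\times w+\nabla\tilde q=0
\end{equation}
for some $\tilde q$. Equivalently, $\alpha=\cG(t)w$ solves
\begin{equation}\label{eq:ham}
\dot\alpha=\cJ\cG(t)^{-1}\alpha.
\end{equation}
Moreover, $\|v(t)\|_{L^2}^2=c\,\langle\cG(t)^{-1}\alpha,\alpha\rangle_{L^2}$.
\end{lemma}

\begin{proof}
Since $\Xi_t$ has constant Jacobian, the map $v\mapsto w$ preserves the divergence and boundary conditions. We have $g_tw=F_t^\tp(v\circ\Xi_t)$ and $(DU-DU^\tp)v=\omega\times v$. For smooth solutions it follows that
\[
\partial_t(g_tw)=F_t^\tp\bigl(\partial_tv+(U\cdot\nabla)v+DU^\tp v\bigr)\circ\Xi_t
=-F_t^\tp(\omega\times v)\circ\Xi_t-\nabla(q\circ\Xi_t).
\]
The first term on the right is $-c^{-1}F_t^\tp(F_tb\times F_tw)=-b\times w$. This gives \eqref{eq:comoving}, and the computation is reversible. Applying $\PP$ gives \eqref{eq:ham}. The energy identity is a change of variables.

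Inverting $\cG(t)$ amounts to solving a Neumann problem, as in Lemma~\ref{lem:elliptic}. Hence \eqref{eq:ham} is a linear ODE on each $H^k_\sigma$, smooth data give smooth solutions, and the general case follows by density.
\end{proof}

\subsection{Rays}

Fix $x\in\overline\Omega_0$ and a unit vector $\nu$. Let $\Pi_\nu$ be the orthogonal projection onto $\nu^\perp$. On this plane put
\[
\gamma_t=\Pi_\nu g_t(x)|_{\nu^\perp},\qquad \sj W=\nu\times W,\qquad \mu=b(x)\cdot\nu.
\]
Since $\Pi_\nu(b\times W)=\mu\,\sj W$ for $W\perp\nu$, the short-wave limit of \eqref{eq:ham} is
\begin{equation}\label{eq:ray}
\dot A=-\mu\,\sj\gamma_t^{-1}A,\qquad A\in\nu^\perp.
\end{equation}
This is the bicharacteristic--amplitude system of \cite{FV91,LH} in the frame of the particles. It is trace-free, so its fundamental matrix $S_t=S_t(x,\nu)$ has determinant one. The following lower bound is classical \cite{FV91,Vi}; in this frame it has a short proof.

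\begin{proposition}\label{prop:ray}
For all $x\in\Omega_0$, unit vectors $\nu$ and times $t$,
\[
\|G(t)\|_{\rm ess}\ge\bigl\|\gamma_t^{-1/2}S_t\gamma_0^{1/2}\bigr\|.
\]
\end{proposition}

\begin{proof}
For $f\in C_c^\infty(\Omega_0;\mathbb C^3)$ and $\lambda\to\infty$,
\begin{equation}\label{eq:symbol}
\PP(fe^{i\lambda\nu\cdot x})=(\Pi_\nu f)e^{i\lambda\nu\cdot x}+O_{L^2}(\lambda^{-1}).
\end{equation}
Indeed, up to errors of this size, the transverse part is the curl of a compactly supported field and the longitudinal part is a gradient.

Take $A_0\in C_c^\infty(\Omega_0;\nu^\perp)$ and $A=S_tA_0$. Define
\[
\alpha^\lambda=\PP(Ae^{i\lambda\nu\cdot x}),\qquad w^\lambda=\PP(\gamma_t^{-1}A\,e^{i\lambda\nu\cdot x}).
\]
By \eqref{eq:symbol}, $\cG w^\lambda=\alpha^\lambda+O(\lambda^{-1})$ and $\dot\alpha^\lambda=\cJ w^\lambda+O(\lambda^{-1})$ on bounded time intervals. Gronwall's inequality shows that the solution of \eqref{eq:ham} with datum $\alpha^\lambda(0)$ is $\alpha^\lambda+O(\lambda^{-1})$. Its energy therefore converges to $c\int|\gamma_t^{-1/2}A|^2\dd x$. The data converge weakly to zero, so
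\[
\|G(t)\|_{\rm ess}^2\ge\frac{\int|\gamma_t^{-1/2}S_tA_0|^2\dd x}{\int|\gamma_0^{-1/2}A_0|^2\dd x}.
\]
It remains to concentrate $A_0$ at the given point and to optimize its direction.
\end{proof}

The area identity for the amplitude system, see \cite[Section~4.2]{Dai}, now shows that zero twist is necessary for stability.

\begin{corollary}\label{cor:twist}
Every smooth steady flow satisfies $\|G(t)\|_{\rm ess}^2\ge\|DX_t\|_{L^\infty}$. In particular, a linearly stable flow has $\varpi'=0$ on every family of invariant tori with action--angle variables.
\end{corollary}

\begin{proof}
Take $\Phi=\mathrm{id}$. Then $\gamma_0=\Id$, and the Gram determinant is $\det\gamma_t=|DX_t^{-\tp}\nu|^2$. The squared norm of a $2\times2$ matrix is at least the modulus of its determinant. Proposition~\ref{prop:ray} thus gives $\|G(t)\|_{\rm ess}^2\ge|DX_t^{-\tp}\nu|^{-1}$. The maximum of the right side over $\nu$ is $\|DX_t\|$. If $\varpi'\ne0$ on some torus, this quantity grows linearly.
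\end{proof}

\section{Floquet growth for threefold and fourfold symmetry}\label{sec:growth}

We now study the family \eqref{eq:family}. Take $h_0=|x|^2-1$ for $|x|\le2$, extended so that $\Omega_0$ is the unit ball. Let $h_\eps=h_0-\eps\chi x_3\re z^m$, where $\chi$ is radial, supported in $|x|\le2$, and equal to one on $|x|\le3/2$. For small $\eps$ we have $\{h_\eps<0\}=\Omega_{m,\eps}$.

\subsection{The first correction}

Let $\be=(1,i,0)$, so that $\nabla z=\be$, $\be\cdot x=z$ and $J\be=-i\be$. Define
\begin{equation}\label{eq:eta}
\eta=c_m\Bigl(\frac m{m-2}z^{m-1}x_3\,\be+\frac1mz^me_3\Bigr),\qquad
\frac1{c_m}=2\Bigl(\frac m{m-2}+\frac1m\Bigr).
\end{equation}

\begin{lemma}\label{lem:expansion}
Let $\zeta_1=\re(e^{imt}\eta)$, and let $\Sigma_t$ be the symmetric part of $D\zeta_1$. As $\eps\to0$,
\[
g_t=\Id+2\eps\Sigma_t+o(\eps),\qquad b=2e_3+o(\eps)
\]
uniformly in $(t,x)$. Moreover, $U_{m,\eps}=K+\eps\re(im\eta)+o(\eps)$ in $C^1(\{|x|\le1/2\})$.
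\end{lemma}

\begin{proof}
Direct computation gives
\[
(im+2J)\eta=ic_m\nabla(z^mx_3),\qquad \Div\eta=0,\qquad 2x\cdot\eta=z^mx_3.
\]
Hence \eqref{eq:DF} maps $\zeta_1$ to $\bigl(0,0,x_3\re(e^{imt}z^m)\bigr)$, which is $-\partial_\eps\mathcal F(0,h_\eps)$. Therefore $\zeta=\eps\zeta_1+o(\eps)$ in $\cX$. The expansion of $g_t$ follows from \eqref{eq:gb}. For $b$, take the time average in \eqref{eq:gb}; the first-order term vanishes because $\curl(\dot\zeta_1+2J\zeta_1)=0$.

Differentiating \eqref{eq:invariance} at $t=0$ gives $U=K+\dot\zeta(0,\cdot)\circ\Phi^{-1}$. We have $R_{-s}\eta(R_sx)=e^{ims}\eta(x)$, so both $\zeta$ and $\zeta_1$ have the symmetry in Step~2 of Proposition~\ref{prop:construction}. Thus $\|\dot\zeta(t)-\eps\dot\zeta_1(t)\|_{H^4}$ is independent of $t$, and it is $o(\eps)$. This proves the last assertion.
\end{proof}

\begin{proposition}\label{prop:nosymmetry}
For small $\eps\ne0$, the flow $U_{m,\eps}$ commutes with no nonzero Killing field.
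\end{proposition}

\begin{proof}
Suppose that $[Z_\eps,U_{m,\eps}]=0$ along a sequence $\eps\to0$, where the Killing fields $Z_\eps$ have unit norm. Write $Z_\eps=a_\eps K+a'_\eps e_3+Z'_\eps$, with $Z'_\eps$ in the span of the horizontal translations and the rotations about the two horizontal coordinate axes. On this span $[K,\cdot]$ is injective. With $U_1=\re(im\eta)$, Lemma~\ref{lem:expansion} gives
\[
[Z'_\eps,K]+\eps[Z_\eps,U_1]=o(\eps)\qquad\text{on }\{|x|\le1/2\}.
\]
Hence $Z'_\eps=O(\eps)$, and $(a_\eps,a'_\eps)\to(a,a')\ne(0,0)$ along a subsequence.

For a vector field $V$, consider the $m$-th Fourier coefficient of $s\mapsto R_{-s}V(R_sx)$. It vanishes for $V=[Z'_\eps,K]$, which contains only the frequencies $\pm1$. Taking this coefficient above, dividing by $\eps$ and passing to the limit, we obtain $(ima+a'\partial_3)\eta=0$. The third component gives $a=0$, and the first then gives $a'=0$. This is a contradiction.
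\end{proof}

\subsection{A hyperbolic averaged matrix}

\begin{proposition}\label{prop:hyperbolic}
Let $m\in\{3,4\}$, $x=(\frac12,0,\frac12)$ and $\nu=(\sin\varphi,0,\cos\varphi)$, where $\cos\varphi=m/4$. There is $\kappa>0$ such that the eigenvalues of $S_\tau(x,\nu)$ are
\[
-\bigl(1\pm2\pi\kappa\eps+o(\eps)\bigr).
\]
\end{proposition}

\begin{proof}
Identify $w=w_1(\cos\varphi,0,-\sin\varphi)+w_2(0,1,0)\in\nu^\perp$ with $W=w_1+iw_2$. Then $\sj$ is multiplication by $i$. By Lemma~\ref{lem:expansion}, $\mu=m/2+o(\eps)$, and \eqref{eq:ray} becomes
\[
\dot A=\Bigl(-\frac m2\,\sj+\eps m\,\sj\,\Pi_\nu\Sigma_t+o(\eps)\Bigr)A.
\]
At $\eps=0$ the solutions are $W=e^{-imt/2}W_0$, and the monodromy is $-\Id$. Variation of constants gives
\begin{equation}\label{eq:monodromy}
S_\tau=-\bigl(\Id+2\pi\eps\,\sj\overline\Sigma+o(\eps)\bigr),
\end{equation}
where $\overline\Sigma$ is the symmetric matrix whose quadratic form in $W_0$ is the time average of $w\cdot\Sigma_tw$ along these solutions.

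From \eqref{eq:eta},
\[
w\cdot D\eta\,w=c_m\frac{m-1}{m-2}\Bigl(mz^{m-2}x_3(\be\cdot w)^2+2z^{m-1}(e_3\cdot w)(\be\cdot w)\Bigr).
\]
Here
\[
\be\cdot w=\frac{1+\cos\varphi}2W-\frac{1-\cos\varphi}2\overline W,\qquad
e_3\cdot w=-\frac{\sin\varphi}2(W+\overline W).
\]
After multiplication by $e^{imt}$, only the term in $W^2$ has nonzero average. At $z=x_3=\frac12$ its coefficient is
\[
\kappa=c_m\frac{m-1}{m-2}\,\frac{1+\cos\varphi}{2^{m+1}}\bigl(m(1+\cos\varphi)-2\sin\varphi\bigr)>0.
\]
The averaged form is thus $\kappa\re W_0^2$, and $\overline\Sigma=\operatorname{diag}(\kappa,-\kappa)$. The matrix $\sj\overline\Sigma$ is trace-free with determinant $-\kappa^2$, so it has the simple eigenvalues $\pm\kappa$. The claim follows from \eqref{eq:monodromy}.
\end{proof}

\section{Stability of the linearized Euler equation}\label{sec:stability}

\subsection{The central stability zone}

\begin{lemma}\label{lem:krein}
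Let $\cJ$ be a bounded skew-adjoint operator on a Hilbert space $\mathcal H$. Let $\cG(t)$ be a norm-continuous $\tau$-periodic family of self-adjoint operators with $\lambda_-\le\cG(t)\le\lambda_+$. Assume that
\[
\vartheta:=\frac{\tau\|\cJ\|}\pi<\lambda_-.
\]
Then the propagator of $\dot\alpha=\cJ\cG(t)^{-1}\alpha$ between any two times has norm at most
\[
e^{2\pi}\Bigl(\frac{\lambda_++\vartheta}{\lambda_--\vartheta}\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
On $L^2(0,\tau;\mathcal H)$ define
\[
\mathcal Tf(t)=\frac12\int_0^tf\dd s-\frac12\int_t^\tau f\dd s.
\]
This is the inverse of $\mathrm d/\mathrm dt$ with antiperiodic boundary conditions. It is diagonal in the basis $e^{i(2n+1)\pi t/\tau}$, and it is skew-adjoint with norm $\tau/\pi$. Since $\cJ$ and $\mathcal T$ commute, their product is self-adjoint with norm at most $\vartheta$. Hence $\mathcal A=\cG-\cJ\mathcal T$ is self-adjoint and $\lambda_--\vartheta\le\mathcal A\le\lambda_++\vartheta$.

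For $y\in\mathcal H$, viewed as a constant function, put $w=\mathcal A^{-1}y$ and $Qy=\int_0^\tau w\dd t$. Then $Q$ is self-adjoint on $\mathcal H$, and
\begin{equation}\label{eq:Q}
\frac\tau{\lambda_++\vartheta}\le Q\le\frac\tau{\lambda_--\vartheta}.
\end{equation}
The function $\alpha=\cG w=y+\cJ\mathcal Tw$ satisfies $\dot\alpha=\cJ w=\cJ\cG^{-1}\alpha$, with
\[
\alpha(0)=(\Id-\tfrac12\cJ Q)y,\qquad \alpha(\tau)=(\Id+\tfrac12\cJ Q)y.
\]
The operator $\cJ Q$ is skew-adjoint for the inner product $\langle Q\cdot,\cdot\rangle$. Therefore $\Id-\frac12\cJ Q$ is invertible, and the monodromy is the Cayley transform
\[
M=(\Id+\tfrac12\cJ Q)(\Id-\tfrac12\cJ Q)^{-1},
\]
which is unitary for that inner product. By \eqref{eq:Q},
\[
\|M^n\|^2\le\frac{\lambda_++\vartheta}{\lambda_--\vartheta},\qquad n\in\mathbb Z.
\]
A general propagator is a power of $M$ composed with two propagators over time intervals of length at most $\tau$. Each of the latter has norm at most $\exp(\tau\|\cJ\|/\lambda_-)\le e^\pi$.
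\end{proof}

\subsection{Energy and Sobolev bounds}

We use the notation of Section~\ref{sec:frame}. The next criterion involves no smallness beyond the stated inequality.

\begin{proposition}\label{prop:criterion}
Let $U$ be a smooth steady flow such that $X_\tau$ is the restriction of a Euclidean isometry. Let $\lambda_-$ be the infimum of the eigenvalues of $g_t(x)$ over all $(t,x)$. If
\begin{equation}\label{eq:criterion}
\tau\|b\|_{L^\infty}<\pi\lambda_-,
\end{equation}
then \eqref{eq:main} and \eqref{eq:main-Hk} hold.
\end{proposition}

\begin{proof}
Since $\Xi_{t+\tau}=X_\tau\circ\Xi_t$, the metric $g_t$ is $\tau$-periodic. For the same reason, the $H^k$ norms of $v$ and $w$ are equivalent uniformly in time. Lemma~\ref{lem:krein} applies to \eqref{eq:ham}, and Lemma~\ref{lem:frame} then gives \eqref{eq:main}. Lemma~\ref{lem:krein} also applies to \eqref{eq:ray}, because $|\mu|\le\|b\|_{L^\infty}$ and $\gamma_t\ge\lambda_-$. Thus the ray propagators are bounded uniformly in $x$, $\nu$ and both times.

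For \eqref{eq:main-Hk}, it suffices to consider smooth solutions of \eqref{eq:comoving}. Let $h_0$ be a defining function of $\Omega_0$, and put $\nu=\nabla h_0/|\nabla h_0|$ in a collar $\mathcal C$ of the boundary. Let $\mathcal Z$ consist of the fields $\nabla h_0\times e_i$ and $\curl(\chi\,e_i\times x)$, $i=1,2,3$, where $\chi\in C_c^\infty(\Omega_0)$ equals one off a thinner collar. These fields are divergence-free and tangent to the boundary. They span $\R^3$ outside the thinner collar, and they span at least $\nu^\perp$ in $\mathcal C$.

\emph{Step 1: tangential derivatives.} Let $\mathcal L^\beta$ be a composition of $|\beta|$ Lie derivatives along fields in $\mathcal Z$, and put $w^\beta=\mathcal L^\beta w$. Then $w^\beta\in H$. Apply $\mathcal L^\beta$ to \eqref{eq:comoving}, viewed as an identity between one-forms. The Leibniz rule gives
\[
\partial_t(g_tw^\beta+r)+b\times w^\beta+\nabla q^\beta=r',\qquad
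\|r\|_{L^2}+\|r'\|_{L^2}\le C\sum_{|\beta'|<|\beta|}\|w^{\beta'}\|_{L^2}.
\]
Hence $\alpha^\beta=\PP(g_tw^\beta+r)$ solves \eqref{eq:ham} with the source $\PP r'-\cJ\cG^{-1}\PP r$. Duhamel's formula and induction on $|\beta|$ yield
\[
\|w^\beta(t)\|_{L^2}\le C(1+|t|)^{|\beta|}\|w(0)\|_{H^{|\beta|}}.
\]
The same bound holds for the componentwise derivatives $Z^\beta w$ along $\mathcal Z$, which differ from $w^\beta$ by such derivatives of lower order.

\emph{Step 2: normal derivatives.} We argue by induction on $k$. For $0\le l\le k$, set
\[
E_l(t)=\|w\|_{H^{k-1}}+\sum_{|\beta|=k}\|Z^\beta w\|_{L^2}
+\sum_{1\le j\le l}\ \sum_{|\beta|=k-j}\|\partial_\nu^jZ^\beta w\|_{L^2(\mathcal C)}.
\]
By Step~1 and the induction hypothesis, $E_0$ grows at most polynomially.

Let $l\ge1$, $|\beta|=k-l$ and $W=\partial_\nu^lZ^\beta w$. Apply $\partial_\nu^{l-1}Z^\beta$ to $\Div w=0$ and to the curl of \eqref{eq:comoving}. Up to tangential derivatives, $\Div=\nu\cdot\partial_\nu$ and $\curl=\nu\times\partial_\nu$. We obtain
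\[
\nu\cdot W=r_1,\qquad \partial_t\bigl(\nu\times(g_tW)+r_2\bigr)+\nu\times(b\times W)=r_3.
\]
Here and below, $\|r_i\|_{L^2(\mathcal C)}\le CE_{l-1}$. The component of the second equation in $\nu^\perp$ has the form
\[
\dot A=-\mu\,\sj\gamma_t^{-1}A+r_5,\qquad A=\gamma_t\Pi_\nu W+r_4.
\]
At each $x\in\mathcal C$ this is \eqref{eq:ray} with a source. Since the ray propagators are uniformly bounded,
\[
E_l(t)\le C\|w(0)\|_{H^k}+C(1+|t|)\sup_{|s|\le|t|}E_{l-1}(s).
\]
Thus $E_k$, which controls $\|w\|_{H^k}$, is bounded by a polynomial in $|t|$ times $\|w(0)\|_{H^k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U$ be given by Proposition~\ref{prop:construction}, so that $X_\tau=R_\tau$. As $\delta\to0$ we have $\zeta\to0$ in $\cX$. By \eqref{eq:gb}, with the formula for $b$ averaged in time, $g_t\to\Id$ and $b\to2e_3$ uniformly. Hence $\lambda_-\to1$ and $\tau\|b\|_{L^\infty}\to4\pi/m$. Since $m\ge5$, condition \eqref{eq:criterion} holds for small $\delta$, and Proposition~\ref{prop:criterion} applies.
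\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
The absence of continuous symmetry is Proposition~\ref{prop:nosymmetry}. For $m\ge5$, stability follows from Theorem~\ref{thm:main}. For $m=3,4$, Proposition~\ref{prop:hyperbolic} gives a ray for which $S_\tau$ has spectral radius $\rho>1$. Since $\gamma_{n\tau}=\gamma_0$ and $S_{n\tau}=S_\tau^n$, Proposition~\ref{prop:ray} gives $\|G(n\tau)\|_{\rm ess}\ge\rho^n$. If $n\tau-\tau<t\le n\tau$, then
\[
\|G(n\tau)\|_{\rm ess}\le\|G(n\tau-t)\|\,\|G(t)\|_{\rm ess}\le C\|G(t)\|_{\rm ess}.
\]
The lower limit in the theorem is therefore at least $\tau^{-1}\log\rho$.
\end{proof}

\subsection{Nonlinear perturbations}

We use the theorem of Ebin and Marsden \cite{EM}. For $s>5/2$, the volume-preserving $H^s$ diffeomorphisms of $\overline\Omega$ form a smooth Hilbert manifold $\mathcal D^s$. The $H^s$ solutions of \eqref{eq:euler} correspond to the integral curves $(X,\dot X)$ of a smooth vector field on $T\mathcal D^s$, through $u=\dot X\circ X^{-1}$.

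\begin{proof}[Proof of Corollary~\ref{cor:nonlinear}]
Let $\Theta$ be the time-$\tau$ map of this vector field, followed by left composition with $R_\tau^{-1}$. The two operations commute. The map $\Theta$ is smooth near $(\mathrm{id},U)$, and it fixes this point because $X_\tau=R_\tau$ and $U\circ R_\tau=R_\tau U$.

A tangent vector at $(\mathrm{id},U)$ has the form $(y_0,v_0+DU\,y_0)$ with $y_0,v_0\in H^s_\sigma$. Writing $v(t)=G(t)v_0$, the corresponding variation of the integral curve is
\[
\delta X=DX_t\Bigl(y_0+\int_0^tDX_{t'}^{-1}\,v(t')\circ X_{t'}\dd t'\Bigr),\qquad
\delta\dot X=v(t)\circ X_t+(DU\circ X_t)\,\delta X.
\]
The maps $X_t$ are periodic and smooth. By \eqref{eq:main-Hk}, the derivative $\Lambda$ of $\Theta$ at the fixed point satisfies $\|\Lambda^n\|\le C_0(1+n)^N$, with $N=N_s+1$.

In a chart centered at the fixed point, the orbit of $(\mathrm{id},u_0)$ under $\Theta$ obeys
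\[
\xi_{n+1}=\Lambda\xi_n+O(|\xi_n|^2),\qquad |\xi_0|\le C_1d.
\]
If $|\xi_j|\le2C_0C_1(1+j)^Nd$ for all $j<n$, then
\[
|\xi_n|\le C_0C_1(1+n)^Nd+C(1+n)^{3N+1}d^2.
\]
Take $a=1/(4N+4)$. For small $d$ the induction closes for all $n\le d^{-a}/\tau+1$, and gives $|\xi_n|\le Cd^{3/4}$.

Smoothness of the flow on $T\mathcal D^s$ extends this bound to intermediate times. Since $U$ is smooth and $u-U=(\dot X-U\circ X)\circ X^{-1}$, we get $\|u(t)-U\|_{H^s}\le Cd^{3/4}\le d^{1/2}$ on $[0,d^{-a}]$. Finally, $v=u-U$ solves \eqref{eq:lin} with the source $-(v\cdot\nabla)v$. By \eqref{eq:main},
\[
\|v(t)\|_{L^2}\le C\|v(0)\|_{L^2}+C\int_0^t\|\nabla v\|_{L^\infty}\|v\|_{L^2}\dd t'.
\]
Since $\int_0^t\|\nabla v\|_{L^\infty}\dd t'\le Cd^{1/2-a}\le C$, Gronwall's inequality gives the $L^2$ bound.
\end{proof}

\appendix

\section{Smoothness of the equilibria}\label{app}

We show that the solution $\zeta$ in Proposition~\ref{prop:construction} is smooth in $x$ when $h$ is smooth. The constant $\delta$ is decreased only once. The argument is the difference-quotient method for an elliptic system whose unknown takes values in the Banach algebra $E=H^1(\T_\tau)$. Note that $\cX=H^4(\Omega_0;E^3)\subset C^2(\overline\Omega_0;E^3)$.

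\medskip
\textbf{The system.}
Take the curl of the first entry of \eqref{eq:F} and use \eqref{eq:weber}. Together with $\det DY=c$, this gives
\begin{equation}\label{eq:N}
\mathcal N(D\zeta)=(0,c)\ \text{ in }\Omega_0,\qquad h(R_tY)=0\ \text{ on }\partial\Omega_0.
\end{equation}
Here $\mathcal N$ is a polynomial map from $E^{3\times3}$ to $E_1:=L^2(\T_\tau)^3\times E$, and it does not depend on $x$. The linearization of \eqref{eq:N} at $\zeta$ is
\[
\mathcal M\phi=\mathcal N'(D\zeta)D\phi,\qquad \mathbf m\cdot\phi\big|_{\partial\Omega_0},\qquad\text{where }\mathbf m=R_{-t}\nabla h(R_tY).
\]
At $(\zeta,h)=(0,h_0)$ we have $\mathbf m=\nabla h_0$ and
\[
\mathcal M\phi=\bigl(\curl(\dot\phi+2J\phi)^\sharp+\curl\bar\phi,\ \Div\phi\bigr).
\]
Apply Lemma~\ref{lem:elliptic} and \eqref{eq:divcurl}, with $k=1$, to each Fourier mode in time. This yields
\begin{equation}\label{eq:apriori}
\|\phi\|_{H^1(\Omega_0;E)}\le C\bigl(\|\mathcal M\phi\|_{L^2(\Omega_0;E_1)}+\|\mathbf m\cdot\phi\|_{H^{1/2}(\partial\Omega_0;E)}+\|\phi\|_{L^2(\Omega_0;E)}\bigr).
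\end{equation}
Positivity of the matrices \eqref{eq:Bl} also gives $|\phi|\le C(|\nu\times B_\ell\phi|+|\nu\cdot\phi|)$ for $\phi\in\mathbb C^3$ and unit vectors $\nu$. Hence
\begin{equation}\label{eq:injective}
\|\phi\|_E\le C\|\mathcal N'(D\zeta)(\phi\otimes\nu)\|_{E_1},\qquad \phi\in E^3.
\end{equation}
Both estimates persist for small $\delta$, because $\mathcal N'(D\zeta)-\mathcal N'(0)$ is then uniformly small and $\mathbf m-\nabla h_0$ is small in $C^1(\overline\Omega_0;E^3)$.

\medskip
\textbf{Tangential derivatives.}
Assume that $\zeta\in H^k(\Omega_0;E^3)$ for some $k\ge4$. Let $Z_1,\dots,Z_k$ be smooth fields tangent to $\partial\Omega_0$, and put $\phi=Z_2\cdots Z_k\zeta\in H^1$. Differentiating \eqref{eq:N} gives
\[
\mathcal M\phi=r_1,\qquad \mathbf m\cdot\phi=r_2\ \text{ on }\partial\Omega_0.
\]
We have $r_1\in H^1(\Omega_0;E_1)$, because $D^2\zeta$ lies in the algebra $H^{k-2}$. We have $r_2\in H^2(\Omega_0;E)$, because $r_2$ involves at most $k-2$ derivatives of $\zeta$.

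The flow $\Psi_\sigma$ of $Z_1$ preserves $\overline\Omega_0$. Put $\phi_\sigma=(\phi\circ\Psi_\sigma-\phi)/\sigma$. The coefficients of $\mathcal M$ are Lipschitz and $\mathbf m$ is $C^2$. Therefore the right side of \eqref{eq:apriori} for $\phi_\sigma$ stays bounded as $\sigma\to0$, and $Z_1\cdots Z_k\zeta\in H^1$. Thus $\zeta\in H^{k+1}_{\rm loc}$. Near the boundary, every derivative of order $k+1$ containing at most one normal derivative lies in $L^2$.

\medskip
\textbf{Normal derivatives.}
In a collar, apply to the first equation of \eqref{eq:N} a derivative of order $k$ containing $j$ normal derivatives, where $1\le j\le k$. By \eqref{eq:injective}, the resulting derivative of $\zeta$ with $j+1$ normal derivatives is bounded pointwise by those of order $k+1$ with at most $j$ normal derivatives, plus terms in $L^2$. Induction on $j$ gives $\zeta\in H^{k+1}(\Omega_0;E^3)$.

It follows that $\zeta\in C^\infty(\overline\Omega_0;E^3)$. Evaluation at $t=0$ is continuous on $E$, so $\Phi\in C^\infty(\overline\Omega_0)$.

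\end{document}
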